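\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{lemm}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rema}[equation]{Remark}

\def\O{{\mathscr O}} \def\PP{{\mathscr P}} \def\CC{{\mathscr C}}
\def\VV{{\mathscr V}} \def\AF{{\mathscr A}}
\def\R{{\bf R}} \def\Z{{\bf Z}} \def\A{{\bf A}} \def\Gm{{\bf G}_m}
\def\one{{\bf 1}}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\begin{document}
\title{The Levi problem for non-archimedean analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Levi problem, in the form given to it by Grauert and Narasimhan, over every
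complete non-trivially valued non-archimedean field: a reduced separated analytic space
without boundary is Stein if and only if it has a strictly plurisubharmonic exhaustion.
There is no restriction on the dimension, the characteristic or the singularities.

It follows that an open subset of a Stein space is Stein as soon as it is defined, near each
boundary point, by a plurisubharmonic inequality. Covering spaces of Stein spaces are Stein,
and so are fibre bundles with Stein base and hyperconvex fibre. In the other direction, the
non-archimedean Serre problem and union problem have negative answers.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section*{Introduction}

Let $K$ be a field, complete for a non-trivial non-archimedean absolute value. By a
{\it space} we mean a reduced, separated, strictly $K$-analytic space without boundary, in
the sense of Berkovich\footnote{Examples are the analytifications of reduced separated
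$K$-varieties, the open polydiscs, and all their open subsets. Open sets, compact sets and
the word ``locally'' always refer to the Berkovich topology, for which a space is Hausdorff
and locally compact. Affinoid domains are strictly affinoid.}.

If $X$ is a space and $L\subset X$ is compact, we put $\|f\|_L=\sup_L|f|$, and we denote by
$\widehat L_X$ the {\it hull} of $L$, i.e.~the set of $x\in X$ such that
$|f(x)|\leq\|f\|_L$ for all $f\in\O(X)$. We say that $L$ is {\it $\O(X)$-convex} if
$\widehat L_X=L$, and that $X$ is:

$\bullet$ {\it holomorphically convex} if hulls of compact sets are compact,

$\bullet$ {\it holomorphically separable} if the $|f|$, for $f\in\O(X)$, separate its
points,

$\bullet$ {\it Stein} if it is the union of affinoid domains $A_0\subset A_1\subset\cdots$,
where $A_n$ is a Weierstrass domain of $A_{n+1}$ contained in the interior of $A_{n+1}$.

\subsection{Pseudoconvexity}
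Kiehl~\cite{Ki2} proved Theorems A and B for Stein spaces, and Maculan and
Poineau~\cite{MP}, building on work of Liu~\cite{Li}, characterized these spaces by the
vanishing of coherent cohomology, and also by holomorphic convexity together with
separability. To apply these criteria one must already control cohomology or global
functions. Over the complex numbers, the solution of the Levi problem, by Oka~\cite{Ok} and
others for domains over ${\bf C}^n$, by Grauert~\cite{Gr} for manifolds and by
Narasimhan~\cite{Na} for singular spaces, produces the global functions from a convexity
condition that can be checked locally. Our aim is to do the same over $K$.

\subsubsection{Plurisubharmonic functions}
If $U$ is a space, let $\PP(U)$ be the set of functions $U\to\R$ that can be uniformly
approximated, on every compact subset of $U$, by functions of the form
$$\tfrac1m\max(\log|f_1|,\dots,\log|f_r|),\qquad
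m\geq1,\quad f_1,\dots,f_r\in\O(U)\ \text{without common zero}.$$
A function $u:X\to\R$ is {\it plurisubharmonic} (psh) if every point has an open
neighbourhood $U$ such that $u_{|U}\in\PP(U)$; in particular psh functions are continuous.
Defining positivity by uniform approximation is the usual practice in non-archimedean
geometry, cf.~\cite{CLD,BFJ,BE}.

We say that a psh function $\varphi$ is {\it strictly psh at $x$} if there are a Stein open
neighbourhood $U$ of $x$ and a psh function $u$ on $U$, equal to $\varphi$ outside a compact
subset of $U$, such that $u(x)>\varphi(x)$. It is {\it strictly psh} if this holds at every
point. An {\it exhaustion} of $X$ is a continuous function $\varphi:X\to\R$ whose sublevel
sets $\{\varphi\leq c\}$ are compact.

\begin{theo}\label{main}
For a space $X$, the following conditions are equivalent:

{\rm (a)} $X$ is Stein.

{\rm (b)} $X$ has a strictly psh exhaustion.

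{\rm (c)} $X$ has a psh exhaustion, and a morphism with discrete fibres to a Stein space.
\end{theo}

\begin{coro}\label{oka}
An open subset of a Stein space, for instance of $\A^n$, is Stein if and only if it has a
psh exhaustion.
\end{coro}

\begin{rema}
{\rm (i)} In (b), no global analytic function on $X$ is assumed to exist. We know of no
earlier result of this kind in dimension $\geq2$, even for open subsets of $\A^2$.

{\rm (ii)} A strictly psh function on a complex manifold can be increased inside an
arbitrarily small ball. Here we cannot ask for $U$ to be arbitrarily small. If the residue
field of $K$ is uncountable, a continuous function on $\A^1$ is constant on all but
countably many of the open unit discs below the Gauss point, and the maximum principle
forbids increasing it inside one of these.

{\rm (iii)} Oka's function $-\log{\rm dist}(\cdot,\A^n\smallsetminus\Omega)$ is in general
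not an exhaustion of $\Omega\subset\A^n$: it is constant if $\Omega$ is an open polydisc.
\end{rema}

\subsubsection{Convexity and approximation}
Th.\,\ref{main} comes with more precise statements.

\begin{theo}\label{runge}
Let $\varphi$ be a psh exhaustion of a space $X$, and let $c\in\R$. Assume that $X$ is
Stein, or that $\varphi$ is strictly psh at every point of $\{\varphi\geq c\}$. Then:

{\rm (i)} $\{\varphi\leq c\}$ is $\O(X)$-convex, and $X$ is holomorphically convex.

{\rm (ii)} Every function analytic in a neighbourhood of $\{\varphi\leq c\}$ is a uniform
limit, on this set, of elements of $\O(X)$.
\end{theo}

\begin{theo}\label{brem}
If $X$ is Stein, every psh function on $X$ belongs to $\PP(X)$.
\end{theo}

The complex counterparts of these results are in \cite{Gr,Na} and \cite{Br} respectively.

\subsection{Conditions at the boundary}
\subsubsection{Open subsets, coverings and bundles}
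A morphism of spaces $\pi:Y\to X$ is {\it locally Stein} if every point of $X$ has an open
neighbourhood $U$ such that $\pi^{-1}(U)$ is Stein. It is {\it locally hyperconvex} if $U$
can be chosen so that, moreover, $\pi^{-1}(U)$ carries a psh function $\rho<0$ for which
$\{\rho\leq-\delta\}\cap\pi^{-1}(N)$ is compact for all $\delta>0$ and all compact
$N\subset U$. When $X$ is the point, we say that $Y$ is {\it hyperconvex}.

\begin{theo}\label{local}
If $X$ is Stein and $\pi:Y\to X$ is locally hyperconvex, then $Y$ is Stein.
\end{theo}

\begin{coro}\label{three}
Let $X$ be a Stein space. The following spaces are Stein:

{\rm (i)} any open subset $\Omega\subset X$ such that each point of $\partial\Omega$ has an
open neighbourhood $U$ with $\Omega\cap U=\{\rho<0\}$ for some psh function $\rho$ on $U$;

{\rm (ii)} any space $Y$ over $X$ which is, locally on $X$, a countable disjoint union of
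finite morphisms;

{\rm (iii)} any space $Y$ which is a locally trivial bundle over $X$ with hyperconvex fibre.
\end{coro}

\begin{rema}
Statement (i) answers Levi's question in its original form, where the hypothesis concerns
only local equations of the boundary; no strictness or regularity is required. Statement
(ii) applies to topological coverings and to the \'etale coverings of de Jong~\cite{dJ} with
countably many sheets, and (iii) to bundles of open polydiscs. Over ${\bf C}$, (ii) and
(iii) correspond to theorems of Stein~\cite{St} and Stehl\'e~\cite{Sh}.
\end{rema}

\subsubsection{Two counterexamples}
Hyperconvexity cannot be dropped from th.\,\ref{local}.

\begin{theo}\label{counter}
{\rm (i) (Serre problem)} There is a locally trivial bundle with fibre $\Gm^2$ over a smooth
Stein curve whose total space is not Stein.

{\rm (ii) (Union problem)} There is a smooth surface which is an increasing union of Stein
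open subsets and is not Stein.
\end{theo}

\begin{rema}
{\rm (i)} These examples are adaptations of complex ones. The first counterexample to
Serre's question is due to Skoda~\cite{Sk}; hyperbolic monomial monodromy was used by
Coeur\'e and Loeb~\cite{CL} and by Zaffran~\cite{Za}. The second example is modelled on
Forn\ae ss~\cite{Fo}.

{\rm (ii)} Neither example is an open subset of a Stein space. We do not decide whether
every locally Stein open subset of $\A^n$ is Stein: for open subsets, our results require
either a psh exhaustion or local hyperconvexity.
\end{rema}

\subsection{Proofs}
We follow the bumping method of Grauert~\cite{Gr} and Andreotti--Grauert~\cite{AG}: one
passes from a sublevel set of $\varphi$ to a larger one by finitely many enlargements, each
taking place in a Stein open set. Two things have to be supplied over $K$.

$\bullet$ There is no Levi form to absorb the Hessian of a cut-off function. We use instead
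cut-off functions which are differences of psh functions. These form a lattice, as do the
model functions in Gubler's density theorem~\cite{Gu}, and this yields exact partitions of
unity (\S\,\ref{s-part}).

$\bullet$ The method needs all the functions involved to lie in $\PP(U)$ for each $U$ of the
chosen covering, whereas the cut-off functions depend on the covering and are only psh.
Refining the covering changes the cut-off functions, so the argument is circular. We break
the circle by running it first for holomorphically separable spaces, where the cut-off
functions come from global analytic functions. Applied to $X\times\A^1$, this case gives
th.\,\ref{brem}, which removes the difficulty in general (chap.\,\ref{c-exh}).

\subsection{Some standard facts}\label{s-facts}
Let $X$ be a space. We denote by $\Int N$ and $\partial N$ the topological interior and
boundary of $N\subset X$.

\subsubsection{Affinoid domains}\label{f-aff}
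Every point has a basis of affinoid neighbourhoods. If $A'$ is an affinoid domain and
$K\langle T_1,\dots,T_n\rangle\to\O(A')$ is surjective, then $\{\max|T_i|<1\}$ is contained
in $\Int A'$. If $A\subset\Int A'$ is affinoid, one can choose the surjection so that
$|T_i|<1$ on $A$ \cite[\S\,2.5]{Be}. As $A$ is reduced, $\|\ \|_A$ defines the Banach
topology of $\O(A)$ \cite[6.2.4]{BGR}. Hence, if $V\subset X$ is open and $\sigma$-compact,
$\O(V)$ is a Fr\'echet space for uniform convergence on compact sets.

\subsubsection{Banach and Fr\'echet spaces}\label{f-ban}
A Banach space of countable type, such as $\O(A)$, is isomorphic to some $K^n$ or to the
space $c_0(K)$ of null sequences, and its closed subspaces are complemented
\cite[th.\,3.16]{vR}. A map of Banach spaces is {\it completely continuous} if it is a norm
limit of continuous maps of finite rank. With the notation above, the surjection onto
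$\O(A')$ has a continuous linear section and the monomials in the $T_i$ tend to $0$ in
$\O(A)$; so $\O(A')\to\O(A)$ is completely continuous if $A\subset\Int A'$.

By the open mapping theorem, null sequences lift to null sequences along a continuous
surjection of Fr\'echet spaces, and a continuous linear map of Fr\'echet spaces with
finite-dimensional cokernel has closed image.

\subsubsection{The theorems of Kiehl}\label{f-kiehl}
If $X=\cup_nA_n$ is Stein, then $H^1(X,\O)=0$ and $\O(X)\to\O(A_n)$ has dense
image~\cite{Ki2}. A morphism is proper if it is without boundary and proper as a continuous
map; this agrees with Kiehl's notion~\cite{Te}. If $Z$ is proper over $K$, then $\O(Z)$ is
finite-dimensional~\cite{Ki1}. A proper morphism whose fibres at rigid points are finite is
finite \cite[9.6.3]{BGR}.

\section{Stein spaces}\label{c-stein}
This chapter collects the elementary properties of Stein spaces that we need. We repeatedly
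use the following observation: if $|f(x)|>\|f\|_L$, then, replacing $f$ by $\lambda f^m$
with $\lambda\in K^*$, we can make $|f(x)|$ as large and $\|f\|_L$ as small as we like.

\subsection{Holomorphic convexity}
If $Z$ is a compact connected analytic subset of $X$, with its reduced structure, then
$\O(Z)$ is a finite field extension of $K$. Thus $|f|$ is constant on $Z$ for all
$f\in\O(X)$. In particular, $Z$ is a point if $X$ is holomorphically separable. The next
lemma is a variant of a criterion in \cite{MP}.

\begin{lemm}\label{crit}
A $\sigma$-compact, holomorphically convex space $X$ whose compact connected analytic
subsets are points is Stein.
\end{lemm}
\begin{proof}
Let $L$ be compact and $\O(X)$-convex, and let $N$ be a compact neighbourhood of $L$. As
$\partial N$ is compact, there are $f_1,\dots,f_r\in\O(X)$ with $\max|f_i|<1$ on $L$ and
$\max|f_i|>1$ on $\partial N$. Then $A=N\cap\{\max|f_i|\leq1\}$ is compact, contains $L$ in
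its interior, and is the preimage of the closed unit polydisc by $(f_i):\Int N\to\A^r$. So
$A$ is proper over this polydisc. The fibres at rigid points are compact analytic subsets of
$X$, hence finite. Therefore $A$ is finite over the polydisc, and is affinoid.

Applying this to the hulls of larger and larger compact sets, we get affinoid domains $A_n$
with union $X$, such that $A_n\subset\Int A_{n+1}$. If the $f_i$ are the functions defining
$A_n$, then $A_n$ is open and closed in the Weierstrass domain $W=\{\max|f_i|\leq1\}$ of
$A_{n+1}$. Since $\O(A_{n+1})$ has dense image in $\O(W)$, some $g\in\O(A_{n+1})$ satisfies
$|g|<1$ on $A_n$ and $|g|>1$ on $W\smallsetminus A_n$. Hence $A_n$ is a Weierstrass domain
of $A_{n+1}$.
\end{proof}

\begin{lemm}\label{basic}
Let $X=\cup_nA_n$ be a Stein space.

{\rm (i)} $X$ is holomorphically separable and holomorphically convex.

{\rm (ii)} $X$ has an exhaustion belonging to $\PP(X)$.

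{\rm (iii)} If $L$ is compact and $\O(X)$-convex, a function analytic in a neighbourhood of
$L$ is a uniform limit on $L$ of elements of $\O(X)$.
\end{lemm}
\begin{proof}
The image of $\O(X)$ is dense in $\O(A_m)$, which separates the points of $A_m$, and $A_n$
is a Weierstrass domain of $A_m$ for $m\geq n$. It follows that $X$ is holomorphically
separable and that $A_n$ is $\O(X)$-convex. This proves (i).

For each $n$, choose finitely many $f_{n,i}\in\O(X)$ such that
$u_n=\max(0,\max_i\log|f_{n,i}|)$ vanishes on $A_n$ and is $\geq n$ on the compact set
$A_{n+2}\smallsetminus\Int A_{n+1}$. Then $\sup_nu_n$ is a finite maximum on each compact
set and is $\geq n$ outside $A_{n+1}$. This proves (ii).

For (iii), let $V$ be an open neighbourhood of $L$, and take $n$ with $L\subset A_n$. Since
$A_n\smallsetminus V$ is compact, finitely many elements of $\O(X)$ define a Weierstrass
domain $W$ of $A_n$ with $L\subset W\subset V$; and $\O(X)$ has dense image in $\O(W)$.
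\end{proof}

\begin{lemm}\label{basis}
Every point of a space has a basis of Stein open neighbourhoods.
\end{lemm}
\begin{proof}
Take affinoid neighbourhoods $A\subset\Int A'$ of the point, and $T_i$ as in
no.\,\ref{f-aff}. The open set $\{\max|T_i|<1\}$ is holomorphically separable, and is
exhausted by the compact sets $\{\max|T_i|\leq r\}$, $r<1$, which are their own hulls in it.
Lemma~\ref{crit} applies.
\end{proof}

\subsection{Sublevel sets}
The set $\PP(U)$ contains the constants and is stable under sums, finite maxima and
multiplication by positive real numbers. It is therefore stable under composition with a
convex non-decreasing function defined on an open interval. The same holds for psh
functions, and both classes are stable under pull-back.

If $u\in\PP(U)$, if $L\subset U$ is compact and if $u(x)>\max_Lu$, approximating $u$ on
$L\cup\{x\}$ produces $f\in\O(U)$ with $|f(x)|>\|f\|_L$. In other words,
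\begin{equation}\label{hull}
\widehat L_U\subset\{u\leq\max\nolimits_Lu\}\qquad\text{if $u\in\PP(U)$.}
\end{equation}

\begin{lemm}\label{sub}
Let $U$ be Stein, $u\in\PP(U)$ and $V=\{u<0\}$.

{\rm (i)} $V$ is Stein, and $\O(U)\to\O(V)$ has dense image.

{\rm (ii)} If $x\in U\smallsetminus V$, there are $g_n\in\O(U)$ tending to $0$ in $\O(V)$
with $|g_n(x)|\geq1$.
\end{lemm}
\begin{proof}
The space $V$ is $\sigma$-compact and holomorphically separable. If $L\subset V$ is compact,
$\widehat L_U$ is a compact subset of $V$ by (\ref{hull}), and it contains $\widehat L_V$.
So (i) follows from lemma~\ref{crit} and (iii) of lemma~\ref{basic}. For (ii), exhaust $V$
by compact sets $L_n$. As $x$ is not in the hull of $L_n$, we can find $g_n$ with
$|g_n(x)|\geq1$ and $\|g_n\|_{L_n}\leq1/n$.
\end{proof}

\section{The bumping method}\label{c-bump}
In this chapter, $\varphi$ is an exhaustion of a space $X$, and we write
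$X_c=\{\varphi\leq c\}$. We prove convexity and approximation for the $X_c$
(prop.\,\ref{key}) under the assumption that suitable partitions of unity exist.

\subsection{Partitions of unity}\label{s-part}
Let $\CC$ be either $\PP(X)$ or the set of psh functions on $X$, and let $\CC-\CC$ be the
vector space of differences of elements of $\CC$. Since
$$\max(v-w,v'-w')=\max(v+w',v'+w)-(w+w'),$$
this space is stable under $\max$, $\min$ and absolute value.

\begin{lemm}\label{cut}
Assume that $X$ is holomorphically separable. If $S\subset X$ is compact and $x\notin S$,
there is $g\in\PP(X)-\PP(X)$, with values in $[0,1]$, equal to $1$ near $x$ and to $0$ near
$S$.
\end{lemm}
\begin{proof}
For each $y\in S$, some $u=\max(\log|f|,\log|\lambda|)$, with $f\in\O(X)$ and
$\lambda\in K^*$, satisfies $u(y)\neq u(x)$. By compactness, a function of the form
$\delta=C\sum_i|u_i-u_i(x)|$ is $>3$ on $S$. Take $g=\max(0,\min(1,2-\delta))$.
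\end{proof}

\begin{defi}\label{adapted}
Let $c<b$. A {\it partition adapted to $[c,b]$} consists of Stein open sets
$U_1,\dots,U_r$ covering $X_b$, and of functions $\chi_k=v_k-w_k$, $1\leq k\leq r$, with
$v_k,w_k$ continuous on $X$, such that:

$\bullet$ the restrictions of $\varphi$, $v_k$, $w_k$ to $U_j$ belong to $\PP(U_j)$, for all
$j$ and $k$;

$\bullet$ $\chi_k\geq0$, $\chi_k=0$ on $X_b\smallsetminus U_k$, and $\sum_k\chi_k=1$ on
$\{c\leq\varphi\leq b\}$.
\end{defi}

\begin{lemm}\label{part}
Let $\mathscr U$ be a covering of $X$ by Stein open sets $U$ such that $\varphi$ and all
elements of $\CC$ restrict to elements of $\PP(U)$. Assume that, for each
$x\in\{c\leq\varphi\leq b\}$, there are $U\in\mathscr U$ and $g\in\CC-\CC$ with $g(x)\neq0$
and $g=0$ on $X_b\smallsetminus U$. Then there is a partition adapted to $[c,b]$.
\end{lemm}
\begin{proof}
Replacing $g$ by $\min(1,C|g|)$, we may assume that $0\leq g\leq1$ and $g=1$ near $x$.
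Choose finitely many pairs $(U_k,g_k)$ with $\max_kg_k=1$ on $\{c\leq\varphi\leq b\}$, and
add pairs $(U_k,0)$ so as to cover $X_b$. Put
$\chi_k=\max(0,g_1,\dots,g_k)-\max(0,g_1,\dots,g_{k-1})$. Then $\chi_k\in\CC-\CC$,
$0\leq\chi_k\leq g_k$ and $\sum_k\chi_k=\max_kg_k$.
\end{proof}

\subsection{Finiteness of cohomology}
\subsubsection{Perturbation of a surjection}
We need a version of Schwartz's theorem valid over any $K$.

\begin{lemm}\label{schwartz}
Let $u:E\to F$ be a continuous linear surjection of Fr\'echet spaces, and let $v$ be a
composite of continuous linear maps
$E\overset{\alpha}{\to}P\overset{\kappa}{\to}Q\overset{\beta}{\to}F$, where $P,Q$ are Banach
spaces of countable type and $\kappa$ is completely continuous. Then $u-v$ has
finite-dimensional cokernel.
\end{lemm}
\begin{proof}
We may assume that $Q=c_0(K)$. The coordinates of $\kappa$ are linear forms on $P$ whose
norms tend to $0$: this is clear for a map of finite rank, and passes to the limit. After
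rescaling them, we can write $v(z)=\sum_na_n(\alpha z)\,y_n$, with $a_n$ a linear form of
norm $\leq1$ on $P$ and $y_n\to0$ in $F$. Write $y_n=u(e_n)$ with $e_n\to0$, and choose
$n_0$ such that $\|\alpha e_n\|\leq\frac12$ for $n\geq n_0$.

The map $\gamma=\sum_{n\geq n_0}a_n(\cdot)\,e_n:P\to E$ is continuous and
$\|\alpha\gamma\|\leq\frac12$. So $1-\gamma\alpha$ is invertible, with inverse
$1+\gamma(1-\alpha\gamma)^{-1}\alpha$. Now $u-v$ differs from the surjection
$u\circ(1-\gamma\alpha)$ by a map of finite rank.
\end{proof}

\subsubsection{The open sets $D(s,t)$}\label{s-D}
Fix a partition adapted to $[c,b]$, and $\eta$ with $0<8\eta<b-c$. For $t\in[0,2]^r$, put
$$\psi_t=\varphi+\epsilon\sum\nolimits_k\big((2-t_k)v_k+t_kw_k\big)
=\psi_0-\epsilon\sum\nolimits_kt_k\chi_k,$$
where $0<\epsilon\leq\eta$ is small enough that $|\psi_t-\varphi|\leq\eta$ on $X_b$ for all
$t$. The first expression shows that $\psi_t\in\PP(U_j)$ for all $j$. For
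$s\in[c+2\eta,b-2\eta]$, put
$$D(s,t)=\{\varphi<b\}\cap\{\psi_t<s\}.$$
This open set is $\sigma$-compact and increases with $s$ and the $t_k$. Its intersection
with $U_j$ is Stein by lemma~\ref{sub}, and we have
\begin{equation}\label{sandwich}
X_c\subset\{\varphi<s-\eta\}\subset D(s,t)\subset\{\varphi<s+\eta\}.
\end{equation}
Let $\one=(1,\dots,1)$ and $t\in[0,1]^r$. We have $\psi_{t+\one}=\psi_t-\epsilon$ on
$\{c\leq\varphi\leq b\}$. Together with (\ref{sandwich}), this shows that the closure of
$D(s,t)$ is compact, and that
\begin{equation}\label{shift}
\overline{D(s,t)}\subset D(s,t+\one),\qquad
D(s,\one)=D(s+\epsilon,0)\ \text{ if $s+\epsilon\leq b-2\eta$.}
\end{equation}

We call {\it elementary} an inclusion $D=D(s,t)\subset D'=D(s,t')$ in which $t'$ is obtained
from $t$ by increasing one coordinate, say $t_j$. Put $B=D'\cap U_j$. Since $\chi_j$ vanishes
on $X_b\smallsetminus U_j$, we have $D'=D\cup B$. Moreover $B$ is Stein, and $D\cap B$ is
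the sublevel set $\{\psi_t<s\}$ of $B$, to which lemma~\ref{sub} applies. The Mayer--Vietoris
sequence therefore reads
\begin{equation}\label{MV}
\O(D)\oplus\O(B)\to\O(D\cap B)\to H^1(D',\O)\to H^1(D,\O)\to0.
\end{equation}

\begin{lemm}\label{finite}
If $t\in[0,1]^r$, then $H^1(D(s,t),\O)$ is finite-dimensional.
\end{lemm}
\begin{proof}
Let $D=D(s,t)$ and $D^+=D(s,t+\one)$. The inclusion $D\subset D^+$ is a composite of $r$
elementary ones, so $H^1(D^+,\O)\to H^1(D,\O)$ is surjective by (\ref{MV}).

The Stein open sets $V_j^+=D^+\cap U_j$ form a covering $\VV^+$ of $D^+$. By (\ref{shift}),
there are compact sets $C_j\subset V_j^+$ covering $\overline D$. By lemmas~\ref{basic}
and~\ref{sub}, we can choose a Stein open set $W_j$ and affinoid domains $A_j,A'_j$ with
$$C_j\subset W_j\subset A_j\subset\Int A'_j\subset A'_j\subset V_j^+.$$
The sets $V_j=W_j\cap D=W_j\cap\{\psi_t<s\}$ are Stein and form a covering $\VV$ of $D$. As
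the members of $\VV$ and $\VV^+$ have no $H^1$, the \v Cech complexes $C^\bullet(\VV)$ and
$C^\bullet(\VV^+)$ of $\O$ compute $H^1(D,\O)$ and $H^1(D^+,\O)$. Hence the map of Fr\'echet
spaces
$$u:Z^1(\VV^+)\oplus C^0(\VV)\to Z^1(\VV),\qquad u(z,f)=z_{|\VV}+\partial f,$$
is surjective.

Let $\AF=(A_j)$ and $\AF'=(A'_j)$. As $X$ is separated, $A_i\cap A_j$ and $A'_i\cap A'_j$
are affinoid, and the first lies in the interior of the second. So the restriction
$C^1(\AF')\to C^1(\AF)$ is completely continuous. Let $\kappa$ be its composite with a
continuous projection of $C^1(\AF)$ onto the closed subspace $Z^1(\AF)$. The map
$v(z,f)=z_{|\VV}$ factors through $\kappa$. By lemma~\ref{schwartz}, the cokernel of $u-v$,
which is $H^1(D,\O)$, is finite-dimensional.
\end{proof}

\subsection{Approximation}
\begin{lemm}\label{step}
Let $D\subset D'=D(s,t')$ be elementary, with $t'\in[0,1]^r$.

{\rm (i)} $\O(D')\to\O(D)$ has dense image.

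{\rm (ii)} If $x\in D'\smallsetminus D$, there is $F\in\O(D')$ with $|F(x)|>\|F\|_{X_c}$.
\end{lemm}
\begin{proof}
The first map of (\ref{MV}) has finite-dimensional cokernel by lemma~\ref{finite}, hence
closed image. This image is dense by lemma~\ref{sub}, so the map is surjective.

Let $f\in\O(D)$, and let $g_n\in\O(B)$ tend to $f$ in $\O(D\cap B)$; such a sequence exists
by lemma~\ref{sub}. Lifting the null sequence $f-g_n$, we write $f-g_n=a_n-b_n$ with
$a_n\to0$ in $\O(D)$ and $b_n\to0$ in $\O(B)$. The functions $f-a_n$ on $D$ and $g_n-b_n$ on
$B$ glue to $F_n\in\O(D')$, and $F_n\to f$ in $\O(D)$. This proves (i).

For (ii), note that $x\in B$. Take $f=0$, and $g_n$ with $|g_n(x)|\geq1$ as in (ii) of
lemma~\ref{sub}. Then $\|F_n\|_{X_c}\to0$, while $|F_n(x)|\geq1$ for large $n$.
\end{proof}

\begin{prop}\label{key}
Assume that there is a partition adapted to $[c_0,b]$ for every $b>c_0$. Then, for all
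$c\geq c_0$:

{\rm (i)} Every function analytic in a neighbourhood of $X_c$ is a uniform limit on $X_c$ of
elements of $\O(X)$.

{\rm (ii)} $X_c$ is $\O(X)$-convex. In particular, $X$ is holomorphically convex.
\end{prop}
\begin{proof}
Let $b>c\geq c_0$; a partition adapted to $[c_0,b]$ is adapted to $[c,b]$. Let $\eta$ be as
in no.\,\ref{s-D}. By (\ref{shift}), one goes from $D(s,0)$ to $D(s+\epsilon,0)$ by $r$
elementary inclusions with parameters in $\{0,1\}^r$. Starting from $s=c+2\eta$ and going on
as long as $s\leq b-2\eta$, we obtain a chain $D_0\subset D_1\subset\dots\subset D_m$ of
such inclusions with
$$X_c\subset D_0\subset\{\varphi<c+3\eta\},\qquad\{\varphi<b-4\eta\}\subset D_m.$$
By lemma~\ref{step}, $\O(D_m)$ has dense image in each $\O(D_i)$.

Any neighbourhood of $X_c$ contains $\{\varphi<c+3\eta\}$ for $\eta$ small. Taking $b=c+2$,
we see that a function analytic near $X_c$ is a uniform limit on $X_c$ of functions analytic
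near $X_{c+1}$. This holds for all $c\geq c_0$. Given $f_0$ analytic near $X_c$ and
$\delta>0$, we can thus find $f_n$ analytic near $X_{c+n}$ with
$\|f_{n+1}-f_n\|_{X_{c+n}}\leq2^{-n}\delta$. The $f_n$ converge to some $f\in\O(X)$, and
$\|f-f_0\|_{X_c}\leq\delta$. This proves (i).

Let $x\notin X_c$. Take $b=\varphi(x)+1$, and $\eta$ so small that
$c+3\eta<\varphi(x)<b-4\eta$. Then $x\in D_i\smallsetminus D_{i-1}$ for some $i$, and
lemma~\ref{step} gives $F\in\O(D_i)$ with $|F(x)|>\|F\|_{X_c}$. This inequality persists if
we approximate $F$ on $X_c\cup\{x\}$ by an element of $\O(D_m)$, and then, using (i),
approximate the latter on $X_{\varphi(x)}$ by an element of $\O(X)$. This proves (ii).
\end{proof}

\section{Spaces with a plurisubharmonic exhaustion}\label{c-exh}
We now construct adapted partitions, in two stages, and prove th.\,\ref{main},
\ref{runge} and~\ref{brem}.

\subsection{The holomorphically separable case}
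\begin{prop}\label{sep}
If $X$ is holomorphically separable and $\varphi$ is a psh exhaustion of $X$, the
conclusions of prop.\,\ref{key} hold for all $c\in\R$.
\end{prop}
\begin{proof}
Apply lemma~\ref{part} with $\CC=\PP(X)$, taking for $\mathscr U$ the set of Stein open sets
$U$ such that $\varphi_{|U}\in\PP(U)$; it is a covering by lemma~\ref{basis}. The functions
$g$ are provided by lemma~\ref{cut}, with $S=X_b\smallsetminus U$.
\end{proof}

\subsection{Global approximation of psh functions}
Following Bremermann~\cite{Br}, we deduce th.\,\ref{brem} from the convexity of Hartogs
sets.

\begin{proof}[Proof of th.\,\ref{brem}]
Let $u$ be psh on the Stein space $X$, let $\delta>0$, and let $\varphi\in\PP(X)$ be an
exhaustion. Since we may subtract a constant from $\varphi$, it is enough to approximate $u$
on $L=\{\varphi\leq0\}$. Let $w$ be the coordinate of $\A^1$, and consider
$$\Psi=\max(\varphi,\,u+\log|w|)$$
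on the holomorphically separable space $Y=X\times\A^1$. Locally on $X$, one can replace
$\log|w|$ by $\max(\log|w|,\log|\lambda|)$, with $\lambda\in K^*$ small, without changing
$\Psi$. So $\Psi$ is psh, and it is an exhaustion of $Y$. By prop.\,\ref{sep}, the set
$M=\{\Psi\leq0\}$ is $\O(Y)$-convex.

An element of $\O(Y)$ is a series $F=\sum_{k\geq0}f_kw^k$ with $f_k\in\O(X)$. For $x\in X$
and $R>0$, let $(x,R)$ be the point of $Y$ above $x$ at which $|F|=\max_k|f_k(x)|R^k$. It
lies in $M$ if and only if $x\in L$ and $R\leq e^{-u(x)}$.

Fix $x\in L$. There is $F$ with $\|F\|_M\leq1$ and $|F|>1$ at $(x,e^{\delta-u(x)})$. The
first condition gives $|f_k|\leq e^{ku}$ on $L$ for all $k$. The second gives an index $k$
with $|f_k(x)|>e^{k(u(x)-\delta)}$, and $k\neq0$ because $|f_0(x)|\leq1$. Thus
$\frac1k\log|f_k|$ is $\leq u$ on $L$, and $>u-\delta$ near $x$.

By compactness, the maximum of finitely many such functions, and of a constant
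$\log|\lambda|\leq\min_Lu$, lies between $u-\delta$ and $u$ on $L$. After reduction to a
common denominator, it has the form required in the definition of $\PP(X)$.
\end{proof}

\subsection{The general case}
\subsubsection{Bumps}
A {\it bump at $x\in X$} is a difference $g$ of two psh functions on $X$ such that
$g(x)\neq0$ and $\supp g$ is a compact subset of a Stein open set.

\begin{lemm}\label{bumps}
{\rm (i)} If some psh function on $X$ is strictly psh at $x$, there is a bump at $x$.

{\rm (ii)} Assume that $X$ has a morphism $\pi$ with discrete fibres to a Stein space. For
every $x\in X$ and every open neighbourhood $U$ of $x$, there is a bump with values in
$[0,1]$ and support in $U$, equal to $1$ near $x$.
\end{lemm}
\begin{proof}
For (i), let $\varphi,U,u$ be as in the definition of strict plurisubharmonicity. Extend $u$
by $\varphi$ outside $U$, and take $g=u-\varphi$.

For (ii), we may assume $U$ Stein. Choose a compact neighbourhood $N\subset U$ of $x$ meeting
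the fibre of $\pi(x)$ only at $x$. Lemma~\ref{cut}, applied to $\pi(x)$ and
$\pi(\partial N)$, gives by pull-back psh functions $v,w$ on $X$ such that $0\leq v-w\leq1$,
with $v-w=1$ near $x$ and $v=w$ near $\partial N$. The function $v'$ equal to $v$ on $N$ and
to $w$ elsewhere is psh, and $g=v'-w$ is as required.
\end{proof}

\subsubsection{The Levi problem}
\begin{theo}\label{general}
Let $\varphi$ be a psh exhaustion of a space $X$.

{\rm (i)} If there is a bump at every point of $\{\varphi\geq c_0\}$, the conclusions of
prop.\,\ref{key} hold for all $c\geq c_0$.

{\rm (ii)} If there is a bump at every point of $X$, then $X$ is Stein.
\end{theo}
\begin{proof}
By th.\,\ref{brem}, a psh function on $X$ restricts to an element of $\PP(U)$ on
{\it every} Stein open set $U$. So lemma~\ref{part} applies, with $\CC$ the set of psh
functions and $\mathscr U$ the set of all Stein open sets. This proves (i).

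In case (ii), $X$ is $\sigma$-compact, and it is holomorphically convex by (i). By
lemma~\ref{crit}, it remains to show that a compact connected analytic subset $Z$ of $X$ is
a point.

Let $u$ be psh on $X$, and suppose that $u(x)<u(y)$ for some $x,y\in Z$. For $C$ large,
$\varphi'=\max(u,\varphi-C)$ is a psh exhaustion with $\varphi'(x)<\varphi'(y)$. By (i), the
set $\{\varphi'\leq\varphi'(x)\}$ is $\O(X)$-convex, so $|f(x)|<|f(y)|$ for some
$f\in\O(X)$. This is impossible, as $|f|$ is constant on $Z$. Hence psh functions on $X$ are
constant on $Z$. A bump at a point of $Z$ is then a non-zero constant on $Z$. So $Z$ lies in
a Stein open set, and is a point.
\end{proof}

\begin{proof}[Proof of th.\,\ref{main} and th.\,\ref{runge}]
Suppose $X$ Stein. It has a psh exhaustion $\varphi$ by lemma~\ref{basic}, and $\varphi$ is
strictly psh at any $x$, as one sees with $U=X$ and $u=\max(\varphi,\varphi(x)+1)$. So (a)
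implies (b) and (c). The converse implications follow from lemma~\ref{bumps} and (ii) of
th.\,\ref{general}. Th.\,\ref{runge} follows from the same lemma and (i) of
th.\,\ref{general}.
\end{proof}

\section{Locally hyperconvex morphisms}\label{c-local}
In this chapter, $X$ is Stein and $\pi:Y\to X$ is locally hyperconvex. We glue the local
functions $\rho$ into a psh exhaustion and prove th.\,\ref{local}. The convex
reparametrization that makes them comparable is the one used by Kerzman and Rosay~\cite{KR}
for domains in ${\bf C}^n$. Functions on $X$ are also viewed as functions on $Y$.

\subsection{Gluing exhaustions}
Fix an exhaustion $\varphi\in\PP(X)$, and let $Y_n=\pi^{-1}(\{\varphi<n\})$.

\begin{lemm}\label{glue}
$Y_n$ has a psh exhaustion.
\end{lemm}
\begin{proof}
By (ii) of lemma~\ref{bumps} and compactness, we can find finitely many pairs
$(U_j,\rho_j)$ as in the definition of local hyperconvexity, compact sets $N_j\subset U_j$,
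and bumps $\chi_j=v_j-w_j$ on $X$, with values in $[0,1]$ and support in $\Int N_j$, such
that $\max_j\chi_j=1$ on $\{\varphi\leq n\}$. Put $\theta=\sum_jw_j$. Each $\theta+\chi_j$
is psh.

For $t<0$, the set $\{\rho_i\leq t\}\cap\pi^{-1}(N_i\cap N_j)$ is compact, so $\rho_j$ is
bounded on it by a negative number. We can therefore choose $t_0<t_1<\dots<0$, with
$t_{k+1}\geq t_k/2$, such that for all $i,j,k$,
$$\rho_i\leq t_k\ \Longrightarrow\ \rho_j\leq t_{k+1}\qquad
\text{on $\pi^{-1}(N_i\cap N_j)$.}$$
Let $\tau:(-\infty,0)\to\R$ vanish below $t_0$, be affine on each $[t_k,t_{k+1}]$, and
satisfy $\tau(t_k)=k$. Since $t_{k+1}-t_k\geq|t_{k+1}|>t_{k+2}-t_{k+1}$, the function $\tau$
is convex. It is non-decreasing and tends to $+\infty$ at $0$. So $u_j=\tau\circ\rho_j$ is
psh, and $u_j\leq u_i+2$ on $\pi^{-1}(N_i\cap N_j)$. For $y\in Y_n$, put
$$\psi(y)=\max_{j:\ \pi(y)\in N_j}\big(u_j+3\theta+3\chi_j\big)(y).$$

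Given $y$, choose $i$ with $\chi_i(y)=1$; then $\pi(y)\in\Int N_i$. If
$\pi(y)\in\partial N_j$, then $\chi_j=0$ and $3\chi_i>2$ near $y$, so the $j$-th term, where
it occurs, is smaller than the $i$-th. Near $y$, the function $\psi$ is thus the maximum of
the terms with $\pi(y)\in\Int N_j$. Hence $\psi$ is psh. It is also bounded below.

The function $\psi+1/(n-\varphi)$ is psh on $Y_n$. Each of its sublevel sets is closed in
$Y_n$, and is contained in the compact set
$\{\varphi\leq n-\delta\}\cap\bigcup_j\big(\{\rho_j\leq-\delta\}\cap\pi^{-1}(N_j)\big)$ for
some $\delta>0$. So it is an exhaustion.
\end{proof}

\begin{lemm}\label{Yn}
$Y_n$ is Stein.
\end{lemm}
\begin{proof}
By lemma~\ref{glue} and th.\,\ref{general}, it suffices to find a bump at each $y\in Y_n$.
Take $(U,\rho)$ as in the definition, with $\pi(y)\in U$. By lemma~\ref{sub}, we may replace
$U$ by $U\cap\{\varphi<n\}$. Let $\chi=v-w$ be a bump on $X$ with values in $[0,1]$ and
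support in $U$, such that $\chi(y)=1$.

The function $\max(\rho+v,w)$ is psh on $\pi^{-1}(U)$, and equals $w$ outside
$\pi^{-1}(\supp\chi)$. It extends by $w$ to a psh function $h$ on $Y_n$. Then $v-h$ equals
$\min(-\rho,\chi)$ on $\pi^{-1}(U)$, and $0$ elsewhere. For small $\delta>0$, the function
$\max(0,v-h-\delta)$ is non-zero at $y$. Its support lies in the compact subset
$\{\rho\leq-\delta\}\cap\pi^{-1}(\supp\chi)$ of the Stein open set $\pi^{-1}(U)$, so it is a
bump.
\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of th.\,\ref{local}]
By lemmas~\ref{Yn} and~\ref{sub}, the maps of Fr\'echet spaces $\O(Y_{n+1})\to\O(Y_n)$ have
dense image. By successive approximation, so do the maps $\O(Y)\to\O(Y_n)$. It follows that
$Y$ is holomorphically separable. If $L\subset Y_n$ is compact, then
$\widehat L_Y\subset Y_n$ by (\ref{hull}), and $\widehat L_Y=\widehat L_{Y_n}$ by density.
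So $Y$ is holomorphically convex. As it is $\sigma$-compact, lemma~\ref{crit} applies.
\end{proof}

\begin{proof}[Proof of cor.\,\ref{three}]
We check local hyperconvexity over a small Stein open set $U\subset X$.

In case (i), at a point of $\partial\Omega$, the set $\Omega\cap U=\{\rho<0\}$ is Stein by
th.\,\ref{brem} and lemma~\ref{sub}, and $\rho$ has the required property. At the other
points we can assume that $\Omega\cap U$ is $U$ or is empty, and take $\rho=-1$.

In case (ii), the preimage of $U$ is a disjoint union of spaces $V_k$, $k\geq1$, finite over
$U$. It is Stein, since the preimage of a Weierstrass domain by a morphism of affinoids is a
Weierstrass domain. Take $\rho=-1/k$ on $V_k$.

In case (iii), the preimage of $U$ is a product $U\times F$ of Stein spaces, hence Stein,
and we pull back $\rho$ from the fibre $F$.
\end{proof}

\section{Counterexamples}\label{c-counter}
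This last chapter proves th.\,\ref{counter}. Varieties are identified with their
analytifications.

\subsection{The Serre problem}
Let $q\in K$ with $0<|q|<1$, let $\widetilde B=\Gm\smallsetminus q^\Z$, and let
$B=\widetilde B/q^\Z$. Then $B$ is a Tate curve with its origin removed; it is affine, hence
Stein. The matrix $M=\left(\begin{smallmatrix}3&2\\1&1\end{smallmatrix}\right)$ has
determinant $1$ and eigenvalues $\lambda^{\pm1}$, with $\lambda=2+\sqrt3>3$. Let $\mu$ be
the automorphism of $\Gm^2$ such that $\mu^*z^m=z^{Mm}$ for $m\in\Z^2$, and let $Y$ be the
quotient of $\widetilde B\times\Gm^2$ by $(x,z)\mapsto(qx,\mu z)$. Since
$\widetilde B\to B$ is a topological covering, $Y\to B$ is a locally trivial bundle with
fibre $\Gm^2$.

\begin{prop}
We have $\O(Y)=\O(B)$. In particular, $Y$ is not Stein.
\end{prop}
\begin{proof}
We may extend scalars and assume $K$ algebraically closed. An element of $\O(Y)$ is a series
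$\sum_mc_m(x)z^m$, with $c_m\in\O(\widetilde B)$ and $c_{Mm}(x)=c_m(qx)$, such that
$|m|^{-1}\log\|c_m\|_N\to-\infty$ for every compact $N\subset\widetilde B$. Suppose that
$c=c_m$ is non-zero for some $m\neq0$.

Let $\eta_n$ and $\zeta_n$ be the Gauss points of the discs $|x|\leq|q|^n$ and
$|x-q^n|\leq|q|^{n+1}$, and consider the real numbers
$$h_n=\log|c(\eta_n)|=\log|c_{M^nm}(\eta_0)|,\qquad
g_n=\log|c(\zeta_n)|=\log|c_{M^nm}(\zeta_0)|.$$
The eigenlines of $M$ are irrational, so $|M^nm|\geq C\lambda^n$ for some $C>0$. Hence
$h_n/\lambda^n$ and $g_n$ tend to $-\infty$ as $n\to+\infty$.

The outgoing slopes of $\log|c|$ at $\eta_n$ have sum $0$. Apart from the three directions
leading to $\eta_{n-1}$, $\eta_{n+1}$ and $\zeta_n$, every direction is an open disc on
which $c$ is analytic, and there the slope is $\leq0$. So the sum of these three slopes is
$\geq0$. The three segments have the same length, and their interiors are skeleta of open
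annuli in $\widetilde B$, on which $\log|c|$ is convex. It follows that
$$3h_n\leq h_{n-1}+h_{n+1}+g_n.$$
For $n\geq n_0$ we have $h_{n-1}\leq0$ and $g_n\leq0$, whence $h_{n+1}\geq3h_n$. Thus
$h_n\geq3^{n-n_0}h_{n_0}$, which contradicts $h_n/\lambda^n\to-\infty$.
\end{proof}

\subsection{The union problem}
Let $a_1,a_2,\dots$ be distinct elements of $K$ with $|a_n|\leq1$, and let $S_n$, for
$n\geq0$, be the smooth affine surface
$$yz=(x-a_1)\cdots(x-a_n).$$
The morphism $S_{n-1}\to S_n$, $(x,y,z)\mapsto(x,y,(x-a_n)z)$, is an isomorphism over each
of the open sets $x\neq a_n$ and $y\neq0$, whose preimages cover $S_{n-1}$. It therefore
identifies $S_{n-1}$ with the complement of the line $x=a_n$, $y=0$. So $S=\cup_nS_n$ is a
smooth separated surface without boundary, and an increasing union of Stein open subsets.

\begin{prop}
$S$ is not holomorphically convex. In particular, it is not Stein.
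\end{prop}
\begin{proof}
The set $L=\{|x|\leq1,\ |y|=1\}$ is compact, as it lies in $S_0=\A^1\times\Gm$. The closed
disc $\{x=a_n,\ z=0,\ |y|\leq1\}$ of $S_n$ has its Gauss point in $L$. By the maximum
principle, its centre $(a_n,0,0)$ belongs to $\widehat L_S$. This point is not in $S_{n-1}$.
So $\widehat L_S$ is contained in no $S_n$, and is not compact.
\end{proof}

\end{document}
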